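# Smooth images of toric varieties are toric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Occhetta–Wiśniewski conjecture: a smooth complex projective variety that is the image of a complete toric variety is toric. The proof also covers non-projective targets and pairs. We use the ramification formula to descend log canonical places along a finite cover of the Cox ring, and a trace construction to turn them into torus actions. These actions split the Cox ring into factors of Picard rank at most one.

## 1. Introduction

We work over $\mathbb C$. Toric varieties are normal.

Lazarsfeld [La] solved a problem of Remmert and Van de Ven by showing that a smooth projective image of $\mathbb P^n$ is $\mathbb P^n$ or a point. Occhetta and Wiśniewski extended this as follows.

**Theorem OW** ([OW, Theorem 1]). *Let $X\to Y$ be a surjective morphism from a complete toric variety onto a smooth projective variety of Picard number one. Then $Y$ is a projective space.*

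They conjectured that every smooth projective image $Y$ of a complete toric variety is toric; see [AWZ1, Conjecture 2]. Beyond Theorem OW, the best previous results that I know are the following.

- Achinger, Witaszek and Zdanowicz [AWZ1, AWZ2] proved the conjecture when $Y$ is a surface, a Fano threefold or a homogeneous space. They also showed that it would follow from their conjecture on liftings of Frobenius. Kawakami and Totaro [KT, To] developed another approach to the low-dimensional cases, through Bott vanishing.
- Sarkar [Sa] proved it for threefolds of Picard number two with $-K_Y$ nef.
- Kawakami, Sarkar and Witaszek [KSW] proved a version for pairs $(Y,D)$ when $Y$ has Picard number one.

We prove the conjecture, and its version for pairs, for every dimension and Picard number.

**Theorem A.** *Let $f\colon X\to Y$ be a surjective morphism from a complete toric variety onto a smooth complete variety. Then $Y$ is toric.*

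*Moreover, let $D\subset Y$ be a reduced divisor such that $f^{-1}(D)$ lies in the toric boundary of $X$. Then the toric structure on $Y$ can be chosen so that $D$ is torus invariant.*

Smoothness is needed. The quotient of $\mathbb P^2$ by a non-abelian finite subgroup of $\mathrm{SL}_2$ has a singularity of type $D$ or $E$, so it is not toric.

**Method.** The plan resembles that of Prokhorov's work [Pr] on Shokurov's characterization of toric varieties, a conjecture later proved in [BMSZ]. Prokhorov uses the canonical bundle formula to carry log canonicity from a variety to its image, and so reduces to Picard number one. He treats that case on the affine cone, using a cover étale in codimension one and a characterization of projective space.

Here the cone is the spectrum of the Cox ring of $Y$. The canonical bundle formula is applied to a finite morphism, where it becomes the ramification formula (2.3). The main new ingredient is the vector field (3.1), which produces a torus action on the target although $f$ is not equivariant. The only deep result used is Theorem OW.

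## 2. Toric covers

### 2.1. The algebraic statement

In Sections 2–4, $A$ is a finitely generated $\mathbb C$-domain of dimension $n\ge1$ with an action of a torus $G$. We also fix a finite, possibly empty, set of *marked* prime elements of $A$. We assume:

- **(H1)** Some one-parameter subgroup of $G$ induces a positive grading: $A=\bigoplus_{j\ge0}A_j$ with $A_0=\mathbb C$.
- **(H2)** $A$ is factorial.
- **(H3)** Every finite extension of normal domains $A\subset A'$ that is unramified in codimension one is trivial.

We use (H3) in the following form. For the integral closure of $A$ in a finite Galois extension of $\operatorname{Frac}A$, the Galois group is generated by the inertia groups of the height-one primes.

Let $M$ be a lattice and $\Theta\subset M_{\mathbb R}$ a full-dimensional rational polyhedral cone. Put $B=\mathbb C[\Theta\cap M]$ and $T=\operatorname{Spec}\mathbb C[M]$. A *toric cover* of $A$ is a finite injective algebra homomorphism $A\to B$ such that:

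- it is equivariant for some homomorphism $G\to T$;
- it sends each marked element to a scalar multiple of a monomial $\chi^m$.

**Theorem B.** *Suppose that $A$ satisfies (H1)–(H3) and has a toric cover. Then $A=R_1\otimes\dots\otimes R_r$, where the $R_i\neq\mathbb C$ are finitely generated, positively graded, factorial algebras with the following properties.*

1. *There are characters $\psi_i$ of $G$ such that $G$ acts on the degree $j$ part of $R_i$ by $\psi_i^{\,j}$.*
2. *Each $\operatorname{Proj}R_i$ is the image of a projective toric variety under a surjective morphism.*
3. *For each marked element $e$, one of the $R_i$ equals $\mathbb C[e]$.*

### 2.2. Notation

Fix a toric cover $A\subset B$. Put $K=\operatorname{Frac}A$, $L=\operatorname{Frac}B$, $d=[L:K]$ and $N=\operatorname{Hom}(M,\mathbb Z)$.

Each $w\in N_{\mathbb R}$ defines a grading of $B$, a derivation $\partial_w$ and a *monomial valuation* of $L$, also written $w$:
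$$\partial_w\chi^m=\langle w,m\rangle\chi^m,\qquad w\Big(\sum b_m\chi^m\Big)=\min_{b_m\ne0}\langle w,m\rangle .$$
For $0\ne b\in B$, let $\operatorname{in}_wb$ be its component of lowest $w$-weight. The function $w\mapsto w(b)$ is a minimum of finitely many rational linear functions, so it is concave.

Let
$$N_H=\{w\in N_{\mathbb Q}:\partial_wA\subset A\}.$$
This is the subspace of those $w$ for which $A$ is a $w$-graded subring. The corresponding subtorus $H\subset T$ preserves $A$ and contains the image of $G$. In particular, the grading in (H1) comes from some $h_0\in N_H$. Since $B$ is integral over $A$, the form $h_0$ is positive on $\Theta\setminus\{0\}$.

Call the cover *maximal* if $\dim N_H$ is largest among all toric covers of $A$. Maximal covers exist because $\dim N_H\le n$.

For $b\in L$, write its characteristic polynomial over $K$ as
$$z^d+c_1(b)z^{d-1}+\dots+c_d(b),$$
and put $c_0(b)=1$. Let $\operatorname{Tr}$ and $\operatorname{Nm}$ be the trace and norm. If $b\in B$, then $c_i(b)\in A$. If moreover $b$ has $H$-weight $\gamma$, then $c_i(b)$ has $H$-weight $i\gamma$.

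For a valuation $v$ of $K$, the Newton polygon gives
$$\min_{u|v}u(b)=\min_{1\le i\le d}\frac{v(c_i(b))}{i}, \tag{2.1}$$
where $u$ runs over the finitely many valuations of $L$ with $u|_K=v$. In particular $v(\operatorname{Tr}b)\ge\min_{u|v}u(b)$. If all the $u(b)$ equal $\lambda$, then $v(\operatorname{Nm}b)=d\lambda$.

### 2.3. The ramification formula

Let $x_1,\dots,x_n$ be the monomials of a basis of $M$, and put $\theta=d\log x_1\wedge\dots\wedge d\log x_n$.

By (H2), there is a rational $n$-form $\omega$ on $\operatorname{Spec}A$ with no zeros or poles in codimension one. It is unique up to a scalar, since $A^*=\mathbb C^*$. Hence it is an eigenvector of $H$. Define
$$J=\omega/\theta\in L,\qquad P=\operatorname{Nm}J .$$
Both are eigenvectors of $H$.

Let $B^+\subset B$ be the ideal of the reduced toric boundary. It is spanned by the $\chi^m$ with $m$ in the interior of $\Theta$.

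**Lemma 2.1.**

1. *We have $J\in B^+$, and every monomial of $B$ divides a power of $P$.*
2. *Every height-one prime of $A$ that ramifies in $L$ contains $P$.*
3. *We have $\operatorname{Tr}(b/J)\in A$ for all $b\in B^+$.*

*Proof.* Let $\mathfrak r\subset B$ be a height-one prime with ramification index $\nu$ over $\mathfrak p=\mathfrak r\cap A$. Put $\delta=1$ if $\mathfrak r$ is a boundary divisor, and $\delta=0$ otherwise. Along $\mathfrak r$, the forms $\omega$ and $\theta$ have orders $\nu-1$ and $-\delta$. Hence
$$\operatorname{ord}_{\mathfrak r}J=\nu-1+\delta. \tag{2.2}$$
This shows that $J\in B^+$. Since $J$ then divides $P$ in $B$, statements (1) and (2) follow.

For $b\in B^+$, (2.2) gives $\nu^{-1}\operatorname{ord}_{\mathfrak r}(b/J)>-1$. The valuations $\nu^{-1}\operatorname{ord}_{\mathfrak r}$, for $\mathfrak r$ over $\mathfrak p$, are the extensions of $\operatorname{ord}_{\mathfrak p}$. So $\operatorname{ord}_{\mathfrak p}\operatorname{Tr}(b/J)>-1$ for every $\mathfrak p$, which proves (3). ∎

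Consider valuations $u=c\operatorname{ord}_E$, where $c\in\mathbb Q_{\ge0}$ and $E$ is a prime divisor on a normal model of the field. We allow $c=0$, the trivial valuation. This class contains every $w\in N_{\mathbb Q}$. It is closed under restriction and extension in $K\subset L$.

For a nonzero rational $n$-form $\eta$, put $\ell_u(\eta)=c(1+\operatorname{ord}_E\eta)$. For a valuation $v$ of $K$ in this class, $\ell(v):=\ell_v(\omega)$ is its log discrepancy.

**Lemma 2.2.** *For every such valuation $u$ of $L$,*
$$\ell(u|_K)=u(J)+\ell_u(\theta)\ \ge\ u(J). \tag{2.3}$$
*Equality holds on the right if and only if $u$ is monomial.*

*Proof.* By the Hurwitz formula, $1+\operatorname{ord}\omega$ is multiplied by the ramification index under pull-back. So $\ell(u|_K)=\ell_u(J\theta)=u(J)+\ell_u(\theta)$.

For the remaining claims we may assume $u=\operatorname{ord}_E$. Choose the basis of $M$ so that $u(x_2)=\dots=u(x_n)=0$. The form $\theta$ has at most a simple pole along $E$, with residue
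$$u(x_1)\,d\log\bar x_2\wedge\dots\wedge d\log\bar x_n.$$
This is nonzero exactly when $u(x_1)\ne0$ and $\bar x_2,\dots,\bar x_n\in\mathbb C(E)$ are algebraically independent. That is the condition for $u$ to be monomial. ∎

## 3. From valuations to gradings

Call $w\in N_{\mathbb Q}$ *totally monomial* if every extension of $w|_K$ to $L$ is monomial. The distinct extensions $w_1,\dots,w_k\in N_{\mathbb Q}$ are then the *conjugates* of $w$. By (2.3), the numbers $w_j(J)$ are all equal.

Call a totally monomial $w$ *separated* if the polynomials $\operatorname{in}_{w_j}J$ have pairwise disjoint supports.

The goal of this section is the following result.

**Proposition 3.1.** *If the cover is maximal, every totally monomial $w$ lies in $N_H$.*

The first step is a polyhedral version of the tie-breaking argument used to construct plt blow-ups.

**Lemma 3.2.** *Let $w$ be totally monomial, with conjugates $w_1,\dots,w_k$, and put $\alpha=w(J)$. Then there is a separated $w'\in\operatorname{conv}(w_1,\dots,w_k)$ with $w'(J)=\alpha$.*

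*Proof.* Put $v=w|_K$ and
$$\Delta=\operatorname{conv}(w_1,\dots,w_k),\qquad \Lambda=\{y\in\Delta:y(J)=\alpha\}.$$
For $m\in\operatorname{Supp}J$, we have $\langle\cdot,m\rangle\ge\alpha$ on $\Delta$. So $\Lambda$ is the union of the faces
$$\Delta_m=\{y\in\Delta:\langle y,m\rangle=\alpha\},\qquad m\in\operatorname{Supp}J.$$

*Step 1: every rational $y\in\Lambda$ is totally monomial, and its conjugates lie in $\Lambda$.*

By concavity, $y(a)\ge v(a)$ for all $a\in A$. Let $u$ be an extension of $y|_K$. By (2.1),
$$u(b)\ge\min_jw_j(b)\qquad\text{for all }b\in B.$$
In particular $u(J)\ge\alpha=y(J)=\ell(y|_K)$. By Lemma 2.2, $u$ is monomial and $u(J)=\alpha$.

Applied to monomials, the displayed inequality says that $\langle u,m\rangle\ge\min_j\langle w_j,m\rangle$ for all $m\in\Theta$. By convex duality, $u=u_1+u_2$ with $u_1\in\Delta$ and $u_2\in\Theta^\vee$. Choose $m\in\operatorname{Supp}J$ with $\langle u,m\rangle=\alpha$. Then $\langle u_2,m\rangle=0$. Since $m$ is interior to $\Theta$, we get $u_2=0$. Thus $u\in\Lambda$.

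*Step 2: choice of $w'$.*

Take $m_1,\dots,m_n\in\Theta\cap M$ spanning $M_{\mathbb Q}$. Let $a_1,\dots,a_p\in A$ be the nonzero coefficients of the characteristic polynomials of $\chi^{m_1},\dots,\chi^{m_n}$. The map
$$\Phi\colon N_{\mathbb R}\to\mathbb R^p,\qquad y\mapsto(y(a_1),\dots,y(a_p))$$
has finite fibres. Indeed, in the equation $\sum_ic_i(b)b^{d-i}=0$, two nonzero terms have the same $y$-value. So the numbers $y(c_i(b))$ leave finitely many possibilities for $y(b)$.

Let $\Lambda_0\subset\Lambda$ be the set where $\Phi$ is lexicographically maximal. Maximizing one coordinate at a time shows that $\Lambda_0$ is a nonempty finite union of rational polytopes. It lies in one fibre of $\Phi$, so it is a finite set of rational points.

Take $w'\in\Lambda_0$. By Step 1, it is totally monomial and its conjugates lie in $\Lambda$. They agree on $A$, so they lie in $\Lambda_0$.

Suppose $w'$ is not separated. Then two distinct conjugates lie in the same $\Delta_m$, and the segment joining them lies in $\Lambda$. By concavity, each coordinate of $\Phi$ on this segment is at least its value at $w'$. So the segment lies in the finite set $\Lambda_0$, a contradiction. ∎

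**Lemma 3.3.** *If the cover is maximal, every separated $w$ lies in $N_H$.*

*Proof.* Let $w=w_1,\dots,w_k$ be the conjugates. Put $v=w|_K$, $\alpha=w(J)$ and $J_j=\operatorname{in}_{w_j}J\in B^+$. For $a\in A$, define
$$\xi(a)=\frac1d\operatorname{Tr}\Big(\frac1J\sum_{j=1}^kJ_j\,\partial_{w_j}a\Big). \tag{3.1}$$
By Lemma 2.1(3), $\xi(a)\in A$. The trace is $K$-linear, so $\xi$ is a derivation of $A$. It commutes with $H$, because each $J_j$ has the same $H$-weight as $J$.

*Step 1: $\xi$ defines a grading that induces $v$.*

Let $0\ne a\in A$ and $\lambda=v(a)$. Put $b=\sum_jJ_j\partial_{w_j}a-\lambda Ja$. For each $i$,
$$b=J_i(\partial_{w_i}a-\lambda a)-\lambda(J-J_i)a+\sum_{j\ne i}J_j\partial_{w_j}a .$$
We have $w_i(\partial_{w_i}a-\lambda a)>\lambda$, $w_i(J-J_i)>\alpha$ and $w_i(\partial_{w_j}a)\ge\lambda$. Separatedness gives $w_i(J_j)>\alpha$ for $j\ne i$. Hence $w_i(b/J)>\lambda$ for all $i$. Taking the trace gives
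$$v\big(\xi(a)-v(a)\,a\big)>v(a). \tag{3.2}$$

The finite-dimensional spaces $\bigoplus_{j\le j_0}A_j$ are $\xi$-stable and exhaust $A$. On the nonzero elements of such a space, $v$ takes finitely many values $\lambda$. By (3.2), the product of the corresponding operators $\xi-\lambda$ kills the space. So $\xi$ is diagonalizable, and its eigenspaces form a ring grading
$$A=\bigoplus_{\lambda\in\mathbb Q}A^\lambda.$$
By (3.2) again, $v=\lambda$ on $A^\lambda\setminus\{0\}$. Thus $v(a)$ is the least $\lambda$ for which the component $a^\lambda$ is nonzero.

*Step 2: a new toric cover.*

Define a linear map $\iota\colon A\to B$ by sending $a\in A^\lambda$ to its component of $w$-weight $\lambda$. For $0\neq a\in A^\lambda$, this component is $\operatorname{in}_wa$. So $\iota$ is an injective, $H$-equivariant algebra homomorphism. Put
$$\Theta'=\{m\in\Theta:\langle w,m\rangle\le\langle w_j,m\rangle\text{ for all }j\},\qquad B'=\mathbb C[\Theta'\cap M].$$
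If $\chi^m$ occurs in $\operatorname{in}_wa$, then $\langle w,m\rangle=v(a)=w_j(a)\le\langle w_j,m\rangle$. Hence $\iota(A)\subset B'$.

Let $b=\chi^m\in B'$ and $\lambda=\langle w,m\rangle=\min_jw_j(b)$. By (2.1), $v(c_i(b))\ge i\lambda$. The component of $w$-weight $d\lambda$ of the characteristic equation of $b$ is therefore
$$b^d+\sum_{i=1}^d\iota(a_i)\,b^{d-i}=0,$$
where $a_i$ is the component of $c_i(b)$ in $A^{i\lambda}$. Thus $B'$ is finite over $\iota(A)$. In particular, $\Theta'$ is full-dimensional.

Let $e$ be a marked element, proportional to $\chi^m$. Then
$$\xi(e)=\frac ed\operatorname{Tr}\Big(\sum_j\langle w_j,m\rangle J_j/J\Big).$$
This trace lies in $A$ and has degree zero, so it is a constant. Hence $e$ is an eigenvector of $\xi$, and $\iota(e)=e$.

So $\iota\colon A\to B'$ is a toric cover. Its image is graded by $w$ and by every element of $N_H$. Maximality gives $\dim(N_H+\mathbb Qw)\le\dim N_H$, so $w\in N_H$. ∎

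The next lemma uses (H3).

**Lemma 3.4.** *If $w\in N_{\mathbb Q}$ and $P$ is $w$-homogeneous, then $w\in N_H$.*

*Proof.* We may assume that $w\in N$ is primitive. Let $\widetilde L$ be the Galois closure of $L/K$, with group $\mathcal G$. Let $\widetilde B$ be the integral closure of $A$ in $\widetilde L$. By Lemma 2.1(2), every height-one prime of $\widetilde B$ with nontrivial inertia contains $P$.

*Step 1: the $w$-grading of $B$ extends to a $\mathbb Q$-grading of $\widetilde B$.*

Inverting the nonzero $w$-homogeneous elements of $B$ gives $L_0[z^{\pm1}]$, where $L_0$ is a field and $z$ is a monomial of weight one. Since $P$ has been inverted, the normalization of this ring in $\widetilde L$ is étale over it.

Over an algebraically closed field of characteristic zero, all connected finite étale covers of $\mathbb G_m$ are Kummer covers. Therefore
$$L\subset\widetilde L\subset L_1(z^{1/\nu})$$
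for some finite extension $L_1/L_0$ and some $\nu\ge1$.

Let $\mathbb C^*$ act on $L_1(z^{1/\nu})$ by fixing $L_1$ and scaling $z^{1/\nu}$. This action preserves $B$ and $L$. It permutes the finitely many fields between $L$ and $L_1(z^{1/\nu})$. As $\mathbb C^*$ is divisible, it preserves each of them. So $\widetilde B$ is a stable subring of $L_1[z^{\pm1/\nu}]$, and hence a graded subring.

*Step 2: Galois conjugation preserves the degree of a monomial.*

Let $b$ be a $\mathcal G$-conjugate of a monomial of $B$. By Lemma 2.1(1), $b$ divides a power of $P$ in the graded domain $\widetilde B$. So $b$ is homogeneous.

Let $g\ne1$ lie in the inertia group of a height-one prime $\mathfrak q\subset\widetilde B$. Then $g$ acts trivially on the residue field. It multiplies a uniformizer by a root of unity, up to terms of higher order. So for some $\zeta\in\mathbb C^*$,
$$\operatorname{ord}_{\mathfrak q}(g(b)-\zeta b)>\operatorname{ord}_{\mathfrak q}b. \tag{3.3}$$

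The prime $\mathfrak q$ is minimal over the homogeneous element $P$, so it is $\mathbb C^*$-stable. Hence the ideals $\{\operatorname{ord}_{\mathfrak q}\ge c\}$ of $\widetilde B$ are graded. If the homogeneous elements $g(b)$ and $b$ had different degrees, (3.3) would therefore fail.

By (H3), such elements $g$ generate $\mathcal G$. Thus all conjugates of a monomial $\chi^m\in B$ have the same degree, and $\operatorname{Tr}\chi^m$ is $w$-homogeneous. These traces span $A=\operatorname{Tr}B$, so $A$ is $w$-graded. ∎

*Proof of Proposition 3.1.* Let $w_1,\dots,w_k$ be the conjugates of $w$, and put $\alpha=w(J)$. Lemmas 3.2 and 3.3 give a convex combination $w'=\sum t_jw_j\in N_H$ with $w'(J)=\alpha$. Then $P$ is $w'$-homogeneous of weight $d\alpha$.

All the $w_j(J)$ equal $\alpha$, so $w_j(P)=d\alpha$ for all $j$. Thus, for $m\in\operatorname{Supp}P$,
$$\langle w_j,m\rangle\ge d\alpha\ \text{ for all }j,\qquad\sum_jt_j\langle w_j,m\rangle=d\alpha .$$
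Fix $j$ with $t_j>0$. It follows that $P$ is $w_j$-homogeneous. By Lemma 3.4, $w_j\in N_H$.

It remains to see that $w=w_j$. Let $b=\chi^m\in B$. Each nonzero $c_i(b)$ is $w_j$-homogeneous of weight $i\langle w_j,m\rangle$. Since $w$ and $w_j$ agree on $K$, this weight equals $w(c_i(b))$. Two nonzero terms of $\sum_ic_i(b)b^{d-i}=0$ have the same $w$-value, which forces $\langle w,m\rangle=\langle w_j,m\rangle$. Hence $w=w_j$. ∎

## 4. Proof of Theorem B

Fix a maximal toric cover. Let $\Gamma$ be the character lattice of $H$, and let $\pi\colon M_{\mathbb R}\to\Gamma_{\mathbb R}$ be the restriction map. Put
$$C=\pi(\Theta),\qquad \Theta_\gamma=\Theta\cap\pi^{-1}(\gamma).$$
Since $h_0\in N_H$ is positive on $\Theta\setminus\{0\}$, the full-dimensional cone $C$ is pointed, each $\Theta_\gamma$ is a polytope, and $\Theta_0=\{0\}$. Write $A_\gamma$ and $B_\gamma$ for the $H$-weight spaces.

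**Step 1. For rational $\gamma,\gamma'\in C$, we have $\Theta_{\gamma+\gamma'}=\Theta_\gamma+\Theta_{\gamma'}$.**

We may assume $\gamma\ne0$. After scaling, we may also assume that $\Theta_\gamma$ is a lattice polytope and that $\bigoplus_{i\ge0}A_{i\gamma}$ is generated by $A_\gamma$.

Consider the ideals $\mathfrak a=A_\gamma A$ and $\mathfrak b=B_\gamma B$. For $b\in B_\gamma$, we have $c_i(b)\in A_{i\gamma}\subset\mathfrak a^i$. So the ideals $\mathfrak aB\subset\mathfrak b$ have the same integral closure. Consequently the normalized blow-up of $\mathfrak b$ is finite over the normalized blow-up of $\mathfrak a$. The Cartier divisor defined by $\mathfrak b$ is the pull-back of the one defined by $\mathfrak a$.

The ideal $\mathfrak b$ is monomial, with Newton polyhedron $Q=\Theta_\gamma+\Theta$. Its normalized blow-up is toric. The invariant prime divisors $E_w$ correspond to the primitive inner facet normals $w\in\Theta^\vee$ of $Q$, and $\mathfrak b$ has order $\min_Qw\ge0$ along $E_w$.

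Suppose $\min_Qw>0$. Then the image of $E_w$ is a component of the divisor of $\mathfrak a$. Every prime divisor above that image is a component of the divisor of $\mathfrak b$, so it is toric. Thus $w$ is totally monomial, and $w\in N_H$ by Proposition 3.1.

The facet inequalities with $\min_Qw=0$ hold on all of $\Theta$. So, for $m\in\Theta$, whether $m$ lies in $Q$ depends only on $\pi(m)$. As $\gamma+\gamma'\in\pi(Q)$, we get $\Theta_{\gamma+\gamma'}\subset\Theta_\gamma+\Theta$. Comparing images under $\pi$ gives $\Theta_{\gamma+\gamma'}\subset\Theta_\gamma+\Theta_{\gamma'}$. The reverse inclusion is clear.

**Step 2. Faces.**

For a face $F$ of $C$, let $\Theta_F=\Theta\cap\pi^{-1}(F)$, and let $M_F$ be the $\mathbb Q$-span of $\Theta_F\cap M$. Put
$$A_F=\bigoplus_{\gamma\in F}A_\gamma,\qquad B_F=\mathbb C[\Theta_F\cap M].$$
Characteristic polynomials show that $B_F$ is finite over $A_F$.

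The ring $A_F$ is the degree zero part of a nonnegative grading of $A$. So it is finitely generated and *factorially closed*: every divisor in $A$ of a nonzero element of $A_F$ lies in $A_F$. In particular $A_F$ is factorial.

If a nonzero element of $\operatorname{Frac}A_F$ is written in lowest terms in $A$, its numerator and denominator lie in $A_F$. Hence
$$\operatorname{Frac}A_F\cap\operatorname{Frac}A_{F'}=\operatorname{Frac}A_{F\cap F'}.$$
We claim that
$$M_F\cap M_{F'}=M_{F\cap F'}. \tag{4.1}$$

Let $m\in M\cap M_F$, and write $m=m_1-m_2$ with $m_1,m_2\in\Theta_F\cap M$. Then $\chi^m=b/a$, where $a=\operatorname{Nm}\chi^{m_2}\in A_F$ and $b\in B_F$ is homogeneous. So $c_i(\chi^m)=c_i(b)/a^i\in\operatorname{Frac}A_F$.

If also $m\in M_{F'}$, these coefficients lie in $\operatorname{Frac}A_{F\cap F'}$. Then $\chi^m$ is algebraic over $\operatorname{Frac}B_{F\cap F'}$, so $m\in M_{F\cap F'}$. This proves (4.1).

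**Step 3. The cone $C$ is simplicial and $\Theta$ is a product.**

Order $M_{\mathbb R}$ lexicographically using a basis of $M$. For rational $\gamma\in C$, let $\sigma(\gamma)\in M_{\mathbb Q}$ be the least point of $\Theta_\gamma$. By Step 1, $\sigma$ is additive. It therefore extends to a linear section $\sigma\colon\Gamma_{\mathbb Q}\to M_{\mathbb Q}$ of $\pi$, which maps the rational span of $F$ into $M_F$. By (4.1),
$$\operatorname{span}F\cap\operatorname{span}F'=\operatorname{span}(F\cap F'). \tag{4.2}$$

Let $r=\dim C$, and choose linearly independent inner facet normals $\varphi_1,\dots,\varphi_r$ of $C$. By (4.2), each line $\bigcap_{j\ne i}\ker\varphi_j$ is spanned by a ray $\tau_i$ of $C$. These rays generate the cone $\{\varphi_1\ge0,\dots,\varphi_r\ge0\}$, which contains $C$. So $C=\tau_1+\dots+\tau_r$ is simplicial.

Step 1 gives $\Theta=\sum_i\Theta_{\tau_i}$. Applying (4.1) to $\tau_i$ and the opposite facet gives $M_{\mathbb Q}=\bigoplus_iM_{\tau_i}$. Thus $\Theta=\prod_i\Theta_{\tau_i}$.

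**Step 4. We have $A=\bigotimes_iR_i$, where $R_i=A_{\tau_i}$.**

Choose $\nu\ge1$ with $M\subset\bigoplus_i\frac1\nu(M\cap M_{\tau_i})$. Put $B_i=\mathbb C[\Theta_{\tau_i}\cap\frac1\nu M]$, a finite extension of $R_i$.

Take a finite Galois extension of $\operatorname{Frac}R_i$ containing $B_i$, with group $\mathcal G_i$. Let $\widetilde R_i$ be the integral closure of $R_i$ in it. By Step 3,
$$\bigotimes R_i\ \subset\ A\ \subset\ B\ \subset\ \bigotimes B_i\ \subset\ \widetilde R:=\bigotimes\widetilde R_i .$$
The ring $\widetilde R$ is a normal domain, and $\prod\mathcal G_i$ acts faithfully on it with invariants $\bigotimes R_i$. Since $A$ is normal, $A=\widetilde R^{\mathcal G'}$ for a subgroup $\mathcal G'\subset\prod\mathcal G_i$.

By (H3), $\mathcal G'$ is generated by elements that fix a divisor of $\prod\operatorname{Spec}\widetilde R_i$ pointwise. Such an element has at most one nontrivial component. Hence $\mathcal G'=\prod\mathcal G_i'$ for subgroups $\mathcal G_i'\subset\mathcal G_i$, and
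$$A=\bigotimes\widetilde R_i^{\mathcal G_i'}.$$

A nonzero element of $A$ that is integral over $R_i$ divides a nonzero element of $R_i$. By factorial closedness, it lies in $R_i$. So $\widetilde R_i^{\mathcal G_i'}=R_i$, as required.

**Step 5. The three properties.**

The $H$-weights of $R_i$ are nonnegative multiples of the primitive generator of $\tau_i$. This gives a positive grading of $R_i$. Since $G$ acts through $H$, property (1) holds.

Property (2) follows from the finite surjective morphism $\operatorname{Proj}B_{\tau_i}\to\operatorname{Proj}R_i$.

Let $e$ be marked. Its divisor on $\operatorname{Spec}B$ is toric, so all extensions of the valuation $\operatorname{ord}_e$ of $K$ are monomial. By Proposition 3.1, $\operatorname{ord}_e=h|_K$ for some $h\in N_H$.

Since $h(e)=1$, the form $h$ is positive on some $\tau_i\setminus\{0\}$. Then $e$ divides every homogeneous element of positive degree of $R_i$. By factorial closedness, $e$ lies in $R_i$ and generates its irrelevant ideal. As $e$ is homogeneous, $R_i=\mathbb C[e]$. This proves (3) and Theorem B. ∎

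## 5. Proof of Theorem A

We may assume $\dim Y>0$.

### 5.1. The Cox ring

The variety $Y$ is smooth, complete and unirational. So it is simply connected and $H^i(Y,\mathcal O_Y)=0$ for $i>0$. (See [Se]; both properties are birational invariants of smooth complete varieties.) Hence
$$\operatorname{Pic}Y=H^2(Y,\mathbb Z)=\operatorname{Hom}(H_2(Y,\mathbb Z),\mathbb Z)$$
is free, say with basis $\mathcal L_1,\dots,\mathcal L_\rho$. Write $\mathcal L^u=\bigotimes\mathcal L_i^{u_i}$, and put
$$A=\bigoplus_{u\in\mathbb Z^\rho}H^0(Y,\mathcal L^u),\qquad \widehat Y=\operatorname{Spec}_Y\bigoplus_{u\in\mathbb Z^\rho}\mathcal L^u,\qquad G=(\mathbb C^*)^\rho .$$
The map $q\colon\widehat Y\to Y$ is a Zariski locally trivial $G$-torsor.

We use two standard facts about the Cox ring $A$ [ADHL, §§1.4 and 1.6]. First, it is factorial. Second, if it is finitely generated, then $\widehat Y$ is an open subset of $S=\operatorname{Spec}A$.

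Mark the prime elements of $A$ that define the components of $D$. We check the hypotheses of Theorem B.

*The toric cover.* Choose invariant Cartier divisors $E_i$ on $X$ with $\mathcal O_X(E_i)\cong f^*\mathcal L_i$. Then $A$ is a graded subring of
$$B=\bigoplus_{u\in\mathbb Z^\rho}H^0\Big(X,\sum u_iE_i\Big).$$
A basis of $B$ is indexed by the pairs $(m,u)$ with $\operatorname{div}\chi^m+\sum u_iE_i\ge0$. These are the lattice points of a rational polyhedral cone $\Theta$. Let $M$ be the group of lattice points in the span of $\Theta$. Then $B=\mathbb C[\Theta\cap M]$, and the $G$-action comes from the projection $M\to\mathbb Z^\rho$.

Let $X\to X'\to Y$ be the Stein factorization. A section of $f^*\mathcal L^u$ descends to $X'$. Since $Y$ is normal, the coefficients of its characteristic polynomial for $X'\to Y$ lie in the spaces $H^0(Y,\mathcal L^{iu})$. Thus $B$ is integral over $A$, and hence finite over $A$. By the Artin–Tate lemma, $A$ is finitely generated.

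A marked element pulls back to a section with invariant divisor, so it is proportional to a monomial. Therefore $A\subset B$ is a toric cover.

*Condition (H1).* The part of $A$ of degree $u=0$ is $\mathbb C$. A nonzero effective divisor on $Y$ is never linearly trivial. So the degrees of a finite set of nonconstant homogeneous generators satisfy no nontrivial relation with nonnegative coefficients. Some integral linear form is therefore positive on all of them.

*Condition (H3).* In the homotopy sequence of $q$, the map
$$\pi_2(Y)=H_2(Y,\mathbb Z)\longrightarrow\pi_1(G)=\operatorname{Hom}(\operatorname{Pic}Y,\mathbb Z)$$
is, up to sign, the Chern class pairing. It is surjective, so $\widehat Y$ is simply connected. By purity of the branch locus, a finite normal cover of $S$ unramified in codimension one is étale over the smooth variety $\widehat Y$. So it is trivial.

### 5.2. Invariance of $\widehat Y$

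The following fact is known from the theory of torus quotients. We include a proof.

**Lemma 5.1.** *If a torus $\mathbb T$ acts on $S$ and commutes with $G$, then it preserves $\widehat Y$.*

*Proof.* Let $y\in\widehat Y$ and $h\in\mathbb T$. The set $\{h'\in\mathbb T:h'y\in\widehat Y\}$ is open and dense. Choose an arc $h(t)\in\mathbb T(\mathbb C[[t]])$ with $h(0)=h$ whose generic point lies in this set.

Since $Y$ is complete, $q(h(t)y)$ extends over $t=0$. Lift this extension to an arc $x(t)\in\widehat Y(\mathbb C[[t]])$. After multiplying by an element of $G(\mathbb C[[t]])$, we may assume
$$x(t)=\mu(t)h(t)y$$
for a one-parameter subgroup $\mu$ of $G$.

Then $\mu(t)y=h(t)^{-1}x(t)$ has a limit $y_0\in S$ at $t=0$, and $y_0$ is fixed by $\mu$. So $x(0)=hy_0\in\widehat Y$ is fixed by $\mu$. As $G$ acts freely on $\widehat Y$, $\mu$ is trivial. Thus $hy=x(0)\in\widehat Y$. ∎

### 5.3. The factors are polynomial rings

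By Theorem B, $S=\prod_{i=1}^rS_i$, where $S_i=\operatorname{Spec}R_i$. Let $0\in S_i$ be the vertex, and put $S_i^*=S_i\setminus\{0\}$ and $W_i=\operatorname{Proj}R_i$.

The gradings define an action of $\mathbb T=(\mathbb C^*)^r$ on $S$, and $G$ acts through $(\psi_1,\dots,\psi_r)\colon G\to\mathbb T$. Since $G$ acts freely on $\widehat Y$, every point of $\widehat Y$ has at least $\rho$ components different from $0$.

By Lemma 5.1, $\mathbb T$ acts on $Y$. By Borel's theorem, it has a fixed point $q(y)$. Write $y=(y_i)$ and let $I=\{i:y_i\ne0\}$. Then $\mathbb Ty=Gy$, so $|I|=\rho$. The map $(\psi_i)_{i\in I}\colon G\to(\mathbb C^*)^I$ is injective, since its kernel fixes $y$. Hence it is an isomorphism.

Put
$$S_I^*=\prod_{i\in I}S_i^*\times\prod_{i\notin I}\{0\},\qquad \widehat Z=\widehat Y\cap\Big(\prod_{i\in I}S_i\times\prod_{i\notin I}\{0\}\Big).$$
Then $\widehat Z$ is closed and $G$-stable in $\widehat Y$, and it is a nonempty open subset of $S_I^*$.

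The dominant morphism $\widehat Z\to\prod_{i\in I}W_i$ factors through the complete variety $q(\widehat Z)$, so it is surjective. The fibres of $S_I^*\to\prod_{i\in I}W_i$ are single $G$-orbits. Hence $\widehat Z=S_I^*$.

Therefore $S$ is smooth along $S_I^*$, and $G$ acts freely there. There are now two cases.

**Case $i\notin I$.** The variety $S_i$ is smooth at its vertex. So $R_i$ is a polynomial ring on homogeneous generators.

**Case $i\in I$.** If $\dim R_i=1$, then $S_i$ is a normal curve, so it is again smooth at its vertex. Assume $\dim R_i\ge2$.

The variety $S_i^*$ is smooth, and $\mathbb C^*$ acts freely on it. So $W_i$ is smooth and projective, $\mathcal O_{W_i}(1)$ is an ample line bundle, and by normality
$$R_i=\bigoplus_{j\ge0}H^0(W_i,\mathcal O(j)).$$
Since $R_i$ is factorial, $\mathcal O(1)$ generates $\operatorname{Pic}W_i$. By Theorem B(2) and Theorem OW, $W_i$ is a projective space. Hence $R_i$ is a polynomial ring on generators of degree one.

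### 5.4. Conclusion

We have shown that $A$ is a polynomial ring on $G$-homogeneous variables. By Theorem B(3), the variables can be chosen to include the equations of the components of $D$.

Let $\mathbb T'$ be the diagonal torus in these variables. It contains $G$, and it preserves $\widehat Y$ by Lemma 5.1. So $\mathbb T'/G$ acts on $Y=\widehat Y/G$ with a dense open orbit isomorphic to $\mathbb T'/G$. Thus $Y$ is toric. Each component of $D$ is defined by a variable, so $D$ is invariant. ∎

## References

[ADHL] I. Arzhantsev, U. Derenthal, J. Hausen, A. Laface, *Cox Rings*, Cambridge University Press, 2015.

[AWZ1] P. Achinger, J. Witaszek, M. Zdanowicz, *Global Frobenius liftability I*, J. Eur. Math. Soc. 23 (2021); arXiv:1708.03777.

[AWZ2] P. Achinger, J. Witaszek, M. Zdanowicz, *Global Frobenius liftability II: surfaces and Fano threefolds*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 24 (2023).

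[BMSZ] M. Brown, J. McKernan, R. Svaldi, H. Zong, *A geometric characterization of toric varieties*, Duke Math. J. 167 (2018), 923–968.

[KSW] T. Kawakami, S. Sarkar, J. Witaszek, *Frobenius liftable hypersurfaces*, arXiv:2507.12198.

[KT] T. Kawakami, B. Totaro, *Endomorphisms of varieties and Bott vanishing*, arXiv:2302.11921.

[La] R. Lazarsfeld, *Some applications of the theory of positive vector bundles*, in: Complete Intersections (Acireale, 1983), Lecture Notes in Math. 1092, Springer, 1984, 29–61.

[OW] G. Occhetta, J. A. Wiśniewski, *On Euler–Jaczewski sequence and Remmert–Van de Ven problem for toric varieties*, Math. Z. 241 (2002); arXiv:math/0105166.

[Pr] Yu. G. Prokhorov, *An application of the canonical bundle formula*, arXiv preprint, November 2002.

[Sa] S. Sarkar, *Images of toric varieties and amplified endomorphism of weak Fano threefolds*, arXiv:2506.16325.

[Se] J.-P. Serre, *On the fundamental group of a unirational variety*, J. London Math. Soc. 34 (1959), 481–484.

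[To] B. Totaro, *Endomorphisms of Fano 3-folds and log Bott vanishing*, arXiv:2305.18660.
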